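# Smooth steady exponential mixers exist on every compact manifold of dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact connected manifold of dimension at least three, with or without boundary, carries a $C^\infty$ time-independent divergence-free vector field whose flow is exponentially mixing. In particular, in every smooth bounded domain of $\mathbb R^3$, one steady incompressible flow mixes all sufficiently regular data exponentially fast, in both the functional and the geometric sense. The theorem also settles the Dolgopyat–Pesin conjecture on the smooth realization of exponential mixing.

## 1. Introduction

Crippa, Lucà and Schulze [CLS] showed that a steady flow in the disk mixes a large class of data at a polynomial rate. They contrasted it with the known exponential mixers, which depend strongly on time. Can a single smooth steady flow, in a given container, mix every datum exponentially fast? In the plane it cannot, because the rate $1/t$ is optimal there [BM]. We show that in higher dimensions there is no obstruction.

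**Theorem A.** *Let $M$ be a compact connected smooth manifold of dimension $d\ge3$, with or without boundary, orientable or not. Let $\mu$ be a smooth positive probability density on $M$. There is a $C^\infty$ vector field $u$, tangent to $\partial M$, whose flow $\Phi_t$ preserves $\mu$, and there are $C,\gamma>0$, such that*
$$\Big|\int\varphi\,(\psi\circ\Phi_t)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-\gamma t}\|\varphi\|_{C^1}\|\psi\|_{C^1}$$
*for all $\varphi,\psi\in C^1(M)$ and $t\ge0$.*

Fix $\kappa\in(0,1)$. As in [CLS], the geometric mixing scale $\mathcal G(\rho)$ is the infimum of the $r$ such that the average of $\rho$, extended by zero, over every ball of radius $r$ has modulus at most $\kappa\|\rho\|_\infty$.

**Corollary B.** *Let $\Omega$ be a smooth bounded connected domain in $\mathbb R^d$, or the torus $\mathbb T^d$, with $d\ge3$. There is a steady divergence-free $u\in C^\infty(\overline\Omega)$, tangent to the boundary, with the following property. For each $\alpha\in(0,1]$ there is $\gamma_\alpha>0$ such that mean-zero solutions of $\partial_t\rho+u\cdot\nabla\rho=0$ satisfy*
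$$\|\rho(t)\|_{\dot H^{-1}}\le C_\alpha e^{-\gamma_\alpha t}\|\rho_0\|_{H^\alpha},\qquad \mathcal G(\rho(t))\le C(\rho_0,\kappa)\,e^{-\gamma_\alpha t}\ \text{ if }\rho_0\in L^\infty\cap W^{\alpha,1}.$$

The dimension restriction is sharp. So is the exponential form of the rate, by Gronwall's inequality. Our fields have zeros and are not explicit, and we do not claim that they solve the Euler equations.

### Previous results

Exponential mixers adapted to the datum were built in [ACM, YZ]. Universal exponential mixers on tori were then obtained with time-periodic fields of limited regularity [EZ, ELM] and with smooth random fields [BCG, Me].

The best result for smooth steady fields is due to Jiang and Zhang [JZ]. They constructed an exponentially mixing flow on $\mathbb T^3$, and hence on $\mathbb T^{3n}$, by surgery on one particular Anosov flow. Exponential mixing is also known for large classes of Anosov flows [Do, Li, TZ], which exist only on special manifolds.

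On an arbitrary manifold of dimension at least three, Hu, Pesin and Talitskaya [HPT] constructed volume-preserving Bernoulli flows, with no rate of mixing. The conjecture that every closed manifold of dimension at least three admits a smooth volume-preserving system with exponential decay of correlations is attributed to Dolgopyat and Pesin in [Ou]. That paper obtains homeomorphisms on a special class of manifolds. Theorem A proves the conjecture in the $C^\infty$ category, for flows and hence for diffeomorphisms isotopic to the identity. To my knowledge it is new even for the three-ball, $S^3$ and $\mathbb T^4$.

### Outline and credits

1. We construct smooth plugs that cut and rearrange a cross-section (§2).
2. The obstruction to cancelling a return map by plugs lies in an abelian group (§3). For closed manifolds it is a cobordism invariant, and it always vanishes (§4).
3. Hence $M$ carries smooth flows that are, up to null sets, suspensions of a hyperbolic toral automorphism under an unbounded roof (§5).
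4. A random conjugation makes recurrence to the singularities of the roof slow (§6). A random time change then gives exponential mixing (§7).

Plugs and their mirror images go back to Wilson [Wi], and volume-preserving plugs appear in [Ku]. The commutator arguments follow ideas of Barrington [Ba] and Nekrashevych [Ne]. The reduction to cobordism generators is modelled on Gromov and Lawson [GL]. Surgery by blowing up and down extends the three-dimensional surgery of [JZ]. Section 6 is a parameter exclusion in the spirit of Benedicks and Carleson, and §7 uses the Laplace transform scheme of Pollicott and Dolgopyat [Do].

### Conventions

Put $m=d-1\ge2$. Vector fields are smooth and tangent to the boundary. A *flow* is a vector field with an invariant smooth positive density. A *transversal* is a hypersurface transverse to the field. It carries the flux measure, which hitting maps preserve. Multiplying the field by a positive function, and dividing the density by it, changes neither orbits nor flux. Maps between transversals are identified if they agree almost everywhere. A function $f$ has *exponential tails* if $\{f>t\}$ has measure at most $Ce^{-ct}$ for large $t$.

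A *cube* is a smoothly embedded copy of $[0,1]^m$ that meets the ambient boundary in a facet or not at all. Integrating the density one coordinate at a time gives a measure-preserving parametrization of any cube by a Euclidean box.

We use three standard facts.

**(F1)** On a connected manifold, a compactly supported smooth function of integral zero is the divergence of a compactly supported field. This gives Moser's theorem. It also lets us extend a divergence-free field given near a compact domain, provided its flux into each complementary component is zero.

**(F2)** Let $E$ be a connected $m$-manifold with a density. Consider finitely many measure-preserving germs with distinct interior sources and distinct interior targets, preserving orientation if $E$ is orientable. They are all germs of the endpoint of one compactly supported measure-preserving isotopy.

**(F3)** For $d\ge3$, all zeros of a flow can be made hyperbolic by adding finitely many small divergence-free fields, supported in small balls or half-balls near the non-hyperbolic zeros. This follows from transversality and the density of hyperbolic matrices among traceless ones.

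## 2. Plugs that cut and paste

Let $E$ be an $m$-manifold with a density. A *plug* is a divergence-free field on $E\times\mathbb R$ such that:

- it equals $\partial_t$ outside a compact subset of $E\times(0,1)$;
- almost every point of $E\times[0,1]$ lies on an orbit segment from $E\times\{0\}$ to $E\times\{1\}$;
- the crossing time has exponential tails.

Let $G(E)$ be the set of transit maps $E\to E$ of plugs. The interval $(0,1)$ can be rescaled, so plugs can be stacked, and can be inserted in a thin flow box over any transversal. Reflecting $t$ and reversing the field inverts the transit map. Thus $G(E)$ is a group. It contains the endpoints of compactly supported measure-preserving isotopies, which we call its *smooth elements*. Homotheties carry plugs on $\mathbb R^m$ to plugs, so these can be placed in any measure-preserving chart.

**Lemma 1.** *Write $z=(x,y)\in\mathbb R\times\mathbb R^{m-1}$. There are a plug on $\mathbb R^m$, symmetric under $x\mapsto-x$, and a ball $B$ centred on $\{x=0\}$, such that the transit map $H$ sends $B^+=B\cap\{x>0\}$ into a compact subset of $\{x>0\}$.*

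*Proof.* Choose a radial $f\in C_c^\infty(\mathbb R^m)$ with $\int f=0$ and $f\le1$, with equality only at $0$. Then $f=\operatorname{div}W$ for a compactly supported radial field $W$. Choose $b\in C_c^\infty(\mathbb R)$ with $0\le b\le1$ and $b=1$ only at $0$. Let $V$ be a symmetric, compactly supported, divergence-free field equal to $((m-1)x,-y)$ near $0$. The field
$$(1-b(t)f(z))\,\partial_t+b'(t)W+b(t)V$$
is divergence-free, and $\dot t>0$ except at the origin. In a small box $O=\{|t|,|x|,|y|\le\delta\}$ we have
$$\dot x/x\ge\tfrac12,\qquad \tfrac{d}{ds}|y|\le-\tfrac12|y|,\qquad 0\le\dot t\le C(t^2+|z|^2).$$

An orbit spends a bounded total time in the modified region outside $O$, and there $|\dot x|\le C|x|$. So the crossing time is at most $C+2\log^+(1/|x|)$. An orbit trapped in backward time eventually lies in $O\cap\{y=0\}$, so such orbits form a null set. After rescaling $t$, we have a plug.

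Centre $B$ at the entry point of the orbit through $z=0$, $t=-\delta/2$. If $B$ is small, orbits from $B^+$ enter the part of $O$ where $t+|y|<x$. The displayed inequalities preserve this condition inside $O$, so these orbits reach $x=\delta$. Afterwards $x$ decreases by at most a bounded factor. ∎

**Lemma 2.** *Let $E$ be connected. Take three disjoint cubes with measure-preserving parametrizations by one box, equally oriented if $E$ is orientable. The map that permutes them cyclically and fixes all other points belongs to $G(E)$.*

*Proof.* **Step 1: small boxes in $\mathbb R^m$.** Take five distant translates of the plug of Lemma 1, with joint transit map $\hat H$. A smooth element $\Pi$ can permute the five copies of a box containing $H(B^+)$ by translations, while fixing their mirror images. Then $\hat H^{-1}\Pi\hat H$ permutes the five copies of $B^+$ by translations and fixes the copies of $B\setminus B^+$. We have no control of it elsewhere.

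Rotating and translating the plug, we find a ball $B_0$ with five fixed translates and the following property. For every half-space $A$ whose boundary passes near the centre of $B_0$, every even permutation of the copies of $A\cap B_0$, fixing the rest of the five balls, is the restriction of an element of $G$. Since $A_5$ is perfect, commutators show that this property passes to intersections of half-spaces. So it holds for every small box $Q$ near the centre.

Let $k\in G$ act on the five balls as the 3-cycle $(Q_1\,Q_2\,Q_3)$ of copies of $Q$. Let $b$ be a smooth element, supported in the first ball, that translates $Q_1$ by a fixed vector to a disjoint box $Q'$. Outside the five balls, $bkb^{-1}$ agrees with $k$. Hence $bkb^{-1}k^{-1}$ is exactly the 3-cycle $(Q_1\,Q'\,Q_2)$. The translations between these boxes do not depend on $Q$.

**Step 2: the boundary.** The plug of Lemma 1 restricts to a plug on $\{x\ge0\}$. Apply it near a point of $\partial E$. Translate the image of $B^+$ to the corresponding place in an interior copy of the full plug, and apply the inverse of that copy. This element of $G$ is supported near the given point and translates a boundary half-ball into the interior.

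**Step 3.** Near each point of the parameter box, Step 2 and (F2) give an element of $G$ that carries the three parametrizations to the three translated charts of Step 1. Subdivide the parameter box finely and multiply the resulting 3-cycles. ∎

## 3. The obstruction

In §§3–4 we fix a connected $E$ with a *Euclidean end*, that is, a closed subset isomorphic, with its density, to $\{|z|\ge1\}\subset\mathbb R^m$. If $E$ is orientable, we orient it, and we require all manifolds to be oriented and all identifications to preserve orientation.

Write $G=G(E)$. Let $\mathcal B$ be the ring of sets generated by the images of cubes under $G$. Let $\Gamma$ consist of the bijections between sets of $\mathcal B$ that agree with elements of $G$ on the pieces of a finite $\mathcal B$-partition. By Lemma 2, applied through a distant copy, $\Gamma$ contains every smooth measure-preserving identification of two cubes.

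**Lemma 3.** *$G$ contains every 3-cycle of disjoint sets of $\mathcal B$ identified by maps in $\Gamma$.*

*Proof.* Call $A$ *free* if, for each compact set, $G$ contains a 3-cycle $(A\,A_1\,A_2)$ with $A_1,A_2$ outside that compact set. Cubes are free. So are $G$-images and disjoint unions of free sets.

Let $A,A'$ be free. Take such cycles $c,c'$ with distant and disjoint auxiliary sets. The commutator subgroup of $\langle c,c'\rangle$ acts as $A_5$ on the five copies of $A\cap A'$ and trivially elsewhere. It therefore contains the restriction of $c$ over $A\cap A'$. So $A\cap A'$ and $A\setminus A'$ are free, and all sets of $\mathcal B$ are free.

After subdivision, the given cycle is $(A\ g_1A\ g_2A)$ with $g_i\in G$. Take $c=(A\,A_1\,A_2)$ with $A_1,A_2$ away from these three sets and from the supports of the $g_i$. Then $c$, $g_1cg_1^{-1}$ and $g_2cg_2^{-1}$ generate a copy of $A_5$ containing the given cycle. ∎

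Let $\mathcal F$ be the group of $\Gamma$-bijections $A\to A$, $A\in\mathcal B$, extended by the identity. The 3-cycles generate a normal subgroup $\mathcal A$ of $\mathcal F$, and $\mathcal A\subset G$. Transporting an element of $\mathcal F$ by a map in $\Gamma$ is the same as conjugating it by two 3-cycles, through a distant copy. In particular, supports can be made disjoint modulo $\mathcal A$, so $\mathcal F/\mathcal A$ is abelian. Hence
$$\mathcal K=\mathcal F/G$$
is an abelian group, and the class $[f]\in\mathcal K$ is invariant under conjugation by $\Gamma$.

For $A\in\mathcal B$, let $\operatorname{sgn}A\in\mathcal K$ be the class of the transposition of $A$ with a disjoint copy. It is additive and $\Gamma$-invariant, and $2\operatorname{sgn}A=0$. It vanishes on cubes, which split into two congruent halves.

Suppose $f\in\Gamma$ is a bijection of $A'$, and every orbit meets a set $A\subset A'$ of $\mathcal B$ within a bounded number of steps. Then $f$ differs from its first-return map $f_A$ by cycles along finitely many towers. Therefore $f_A\in\Gamma$ and
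$$[f]=[f_A]+\operatorname{sgn}(A'\setminus A).\tag{1}$$

### Sections

A flow on a compact $d$-manifold is *admissible* if all its zeros are hyperbolic. We use the same word for divergence-free fields on $E\times[0,1]$ that have only hyperbolic zeros and equal $\partial_t$ outside a compact subset of $E\times(0,1)$.

A *section* is a finite disjoint union $S$ of transversal cubes such that, for every neighbourhood $O$ of the zeros, orbit segments missing $S$ spend a uniformly bounded time outside $O$. We also allow transversal pieces that are unions of adjacent cubes. Sliding these cubes along the flow for small distinct times separates them without changing the return map.

**Lemma 4.** *Let $X$ be admissible.*

1. *There are sections disjoint from any given finite family of compact transversals. Near any given compact set, their pieces and return segments can be taken arbitrarily small in diameter.*
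2. *Return times to a section have exponential tails. A return segment crosses a given compact transversal a bounded number of times.*
3. *In a connected manifold, finitely many disjoint transversal cubes lie in one connected transversal.*

*Proof.* (1) Remove small isolating balls around the zeros, and cover the rest of the compact set by finitely many short flow boxes. Treat their transversals one at a time. Cover each by small pieces, and slide the pieces for small distinct times off the transversals already present. This is possible because an orbit meets those at a discrete set of times. In the covered region, a segment missing the resulting pieces lies in one isolating ball, except near its ends. Hyperbolicity gives the required time bound.

(2) The second assertion is immediate from the definition. A return segment of duration $t$ stays near a single zero for a time at least $ct-C$. That zero has an expanding direction, because its linearization is traceless. So such points have exponentially small measure.

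(3) Since $d\ge3$, the cubes can be joined by disjoint arcs nowhere tangent to $X$. Thicken the arcs to transversal bands. ∎

Identify the cubes of a section with disjoint boxes in the end of $E$, and let $P$ be the return map. For a flow on $E\times[0,1]$, identify top and bottom and let $P$ be the return map to $E\sqcup S$. In this case we discard the part of $E$ outside a large set of $\mathcal B$, where $P$ is the identity.

**Lemma 5.** *The map $P$ belongs to $\Gamma$. The class $\operatorname{ob}(X)=[P]\in\mathcal K$ does not depend on the section. It is zero for flows on $E\times[0,1]$.*

*Proof.* First take a flow on $E\times[0,1]$. Place two copies $S',S''$ of $S$ far out in $E\times\{1/2\}$. Join $S,S',S''$ in a connected transversal, and use Lemma 2 to insert along it a plug realizing
$$c:\ S''\to S\to S'\to S''.$$
Each orbit that reaches $S$ is now sent to $S'$ and leaves. Each segment that starts on $S$ is fed from $S''$. By Lemma 4(2), the whole field is a plug on $E$.

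Its transit map $g\in G$ is the first-return map of $P\circ c$ to $E$, and the return time is at most two. One recovers $P$ piecewise from $g$ and $c$, because the points sent to $S'$ are exactly the arrivals at $S$. Thus $P\in\Gamma$, and (1) gives $[P]=[g]+\operatorname{sgn}S=0$.

Now take a compact manifold and a section with small cubes and small return segments. All return segments from one cube, and the cubes they reach, lie in a coordinate ball or half-ball. Embed it in the interior of $E\times[0,1]$, extending the flow across the boundary if necessary. After a time change, (F1) and (F3) extend the flow to an admissible one, and Lemma 4 extends the cubes to a section. On the given cube, $P$ is piecewise a bounded power of the new return map. So $P\in\Gamma$.

For an arbitrary section $S$, choose such a fine section $S_1$ disjoint from it, and subdivide the cubes of $S$. The return map to $S\cup S_1$ is then in $\Gamma$. By (1), so is the return map to $S$, and the sections $S$, $S\cup S_1$ and $S_1$ have the same class. One $S_1$ serves for any two given sections. ∎

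## 4. The obstruction vanishes

**Lemma 6.** *For $i,j\in\{1,2\}$, let $X_{ij}$ be an admissible flow on $U_i\cup V_j$, where the $U_i$ are compact and all gluings are along one compact hypersurface $Y$. Suppose $X_{ij}$ is independent of $j$ near $U_i$ and independent of $i$ near $V_j$. Then*
$$\operatorname{ob}(X_{11})+\operatorname{ob}(X_{22})=\operatorname{ob}(X_{12})+\operatorname{ob}(X_{21}).$$

*Proof.* Build fine sections, starting with the same cubes in a collar of $Y$ for all four flows. Call a cube *inner* if it meets $U_i$ and *outer* otherwise. Then $X_{11}\sqcup X_{22}$ and $X_{12}\sqcup X_{21}$ have the same section.

Their return maps differ by the transposition of two copies of $A\sqcup A'$. Here $A$ is the set of arrivals at outer cubes from inner ones, and $A'$ is the set of arrivals at inner cubes from outer ones. If $S_{\rm in}$ is the union of the inner cubes for $X_{11}$, then
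$$P(S_{\rm in})\sqcup A'=S_{\rm in}\sqcup A.$$
So $\operatorname{sgn}A=\operatorname{sgn}A'$, and the transposition has class zero. ∎

**Lemma 7.** *Let $N$ be compact, with $\partial N=\emptyset$ or $\partial E\neq\emptyset$. All admissible flows on $N$ have the same class, denoted $\operatorname{ob}(N)$.*

*Proof.* After a time change, two flows $X,X'$ preserve the same density. Write $X'-X=Y_1+\dots+Y_k$, where each $Y_i$ is divergence-free and supported inside a ball, a half-ball or a solid torus $U_i$. This is possible because the flux class lies in $H_1(N;\mathbb R)$, which is spanned by orientation-preserving embedded loops. The remaining flux form has a primitive vanishing on $\partial N$, which we split by a partition of unity.

If $k=1$, embed $U_1$ in $E\times(0,1)$ with connected complement, sending boundary to boundary. Give $X$ and $X'$ the same admissible extension. Lemmas 5 and 6 give $\operatorname{ob}(X)=\operatorname{ob}(X')$.

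If $k>1$, the non-hyperbolic zeros of $X+Y_1$ lie in $\operatorname{supp}Y_1\cap\bigcup_{j>1}\operatorname{supp}Y_j$. Remove them by (F3), using fields supported inside the sets $U_1\cap U_j$. Add these fields to $Y_1$, subtract them from the corresponding $Y_j$, and use induction. ∎

### Blow-ups

Let $B$ be a closed submanifold of the interior of $N$, with normal bundle $V$ of rank $k$ and fibre coordinate $y$.

- The *spherical blow-up* replaces a tubular neighbourhood of $B$ by $S(V)\times[0,1)$, with collar coordinate $v=|y|^k$.
- Identifying antipodal points of the new boundary gives the *real blow-up*.
- Suppose $V$ is *twisted complex*, meaning that its structure group is generated by $U(k/2)$ and complex conjugation. Collapsing the Hopf circles of the new boundary, with $\sqrt v$ as radial coordinate, gives the *complex blow-up*.

Call an admissible flow *adapted* if three conditions hold near $B$. It acts linearly on the fibres (complex linearly in the last case). Its density is constant on fibres. At each zero in $B$, its normal part is diagonal with distinct real eigenvalues, over $\mathbb R$ or $\mathbb C$ as appropriate.

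Adapted flows exist. Lift a generic field on $B$ linearly, add a multiple of the radial field to cancel the divergence, and use (F1) and (F3).

On the collar an adapted flow has the form $Z-(\operatorname{div}Z)\,v\,\partial_v$, where $Z$ is the induced field on $S(V)$. It therefore lifts to a smooth flow on the blow-up. The lift is admissible. Its new zeros are the eigendirections, and its eigenvalues there are those along $B$, differences of normal eigenvalues, and a nonzero multiple of a normal eigenvalue.

**Lemma 8.** *An adapted flow and its lift have the same class.*

*Proof.* We first show that polar coordinates belong to $\Gamma$. For $a\in\mathbb R^{m-1}$ with $\gamma_a=1+\sum a_i>0$, define the measure-preserving map
$$M_a(u,y)=\big(u^{\gamma_a}/\gamma_a,\ (u^{-a_i}y_i)_i\big),\qquad u>0.$$
Suppose all $a_i<0$. Up to linear maps, $M_a$ is then the hitting map from $\{w=1\}$ to $\{u=\text{const}\}$ for the divergence-free saddle
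$$\dot u=u,\qquad \dot y_i=a_iy_i,\qquad \dot w=-\gamma_aw.$$
Extend this saddle from a large ball to an admissible flow, and include the two transversals in a section. Lemma 5 shows that $M_a\in\Gamma$ on every box in $\{u\ge0\}$.

Now let all $a_i\in\{0,1\}$, and choose small $b_i<0$. Up to a linear map, $M_bM_a^{-1}=M_c$ with $c_i=(b_i-a_i)/\gamma_a<0$. So $M_a^{-1}\in\Gamma$ on boxes. In measure-preserving charts, the projections from the spherical blow-up to $N$ and to the other blow-ups have this form.

Choose a section of $N$ whose pieces meeting $B$ are disk bundles over transversal cubes of $B$. Its preimage is a finite union of cubes, and we claim that it is a section. By projection, it suffices to bound the time spent, away from the lifted zeros, close to the fibre over a zero. On that fibre the flow is the gradient flow of a Rayleigh quotient. Close to the fibre, this quotient increases at a definite rate outside any given neighbourhood of the lifted zeros. Each passage between lifted zeros thus has bounded duration and ends at a higher critical value. This proves the claim.

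The two return maps are conjugate by the projection, which lies in $\Gamma$. ∎

### Cobordism

The *projective completion* of a real or twisted complex bundle $V$ of positive rank is obtained by completing each fibre to a real or complex projective space. We need the following consequence of classical computations.

> In positive dimensions, the unoriented cobordism groups are generated by projective completions. The oriented groups are generated by oriented completions of twisted complex bundles.

The product of a completion with any closed manifold is again a completion. So the statement follows from these three results.

- The unoriented ring is generated by real projective spaces and the Dold manifolds $P(i,n)=(S^i\times\mathbb{CP}^n)/((x,z)\sim(-x,\bar z))$ with $n>0$ [Dol].
- The oriented ring modulo torsion is generated by complex projective spaces and the Milnor hypersurfaces $H_{ij}\subset\mathbb{CP}^i\times\mathbb{CP}^j$ of real dimension divisible by four (Milnor, Novikov; see [St]). Here $i+j$ is odd, so we may assume $i<j$. Then $H_{ij}$ is the projectivization of a bundle over $\mathbb{CP}^i$ with a trivial summand.
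- By Wall [Wa], the torsion is generated by the hypersurfaces dual to $w_1$ in products of the manifolds $\mathbb{CP}^n$, $P(i,n)$ and $Q(i,n)$, with $n>0$ even. Here $Q(i,n)$ is the mapping torus of the map of $P(i,n)$ induced by a reflection of $S^i$. Each such product is a $\mathbb{CP}^n$-bundle whose structure group is generated by conjugation. Since $n$ is even, $w_1$ comes from the base. So the hypersurface is the restriction of this bundle to a hypersurface of the base.

**Proposition 9.** *For every $N$ as in Lemma 7, $\operatorname{ob}(N)=0$.*

*Proof.* First consider closed manifolds. A surgery replaces $S^{a-1}\times D^b$ by $D^a\times S^{b-1}$, where $a+b=d+1$ and $a,b\ge1$. The two manifolds have a common spherical blow-up, with collar $S^{a-1}\times S^{b-1}\times[0,1)$. Let $Z_1,Z_2$ be the fields induced on the spheres by generic traceless diagonal matrices $A_1,A_2$. Extend
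$$Z_1+Z_2-(\operatorname{div}Z_1+\operatorname{div}Z_2)\,v\,\partial_v$$
to an admissible flow. On $S^{a-1}\times D^b$ it reads $\dot y=(A_2-b^{-1}\operatorname{div}Z_1)y$, and symmetrically on $D^a\times S^{b-1}$. So it is the lift of an adapted flow on each manifold, and surgery preserves $\operatorname{ob}$.

The class is additive under disjoint union. Surgery from $S^d\sqcup S^d$ to $S^d$ gives $\operatorname{ob}(S^d)=0$. Hence $\operatorname{ob}$ is a homomorphism on the cobordism group, oriented if $E$ is oriented and unoriented otherwise. The completion of $V$ is the real or complex blow-up of the sphere bundle $S(V\oplus\mathbb R)$ along a section, and this sphere bundle bounds. By Lemma 8, $\operatorname{ob}$ vanishes on generators.

Now suppose $\partial E\ne\emptyset$, and build $N$ from handles. Apply Lemma 6 with $U_1$ a neighbourhood of the attaching sphere of a $k$-handle, and $U_2$ its union with the handle. Compare with the standard attachment to $D^d$. Compatible flows are obtained by perturbing the zero field, first near the cut and then elsewhere. The handle changes the class by
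$$\operatorname{ob}(S^k\times D^{d-k})-\operatorname{ob}(D^d).$$
Each of these manifolds is $S^d$ or a spherical blow-up of $S^d$. So both terms vanish. ∎

## 5. Realizing a toral automorphism

Fix a hyperbolic $T\in SL_m(\mathbb Z)$, acting on $\mathbb T^m$. Call $\Delta:\mathbb T^m\to[1,\infty]$ a *depth function* if, for some $a>0$, the $e^{-t}$-neighbourhood of $\{\Delta\ge t\}$ has measure at most $Ce^{-at}$. Call a diffeomorphism $h$ of $\mathbb T^m$ *small* if it is the endpoint of a smooth volume-preserving isotopy that stays sufficiently $C^0$-close to the identity.

**Proposition 10.** *There are finitely many depth functions $D_i$ and volume-preserving diffeomorphisms $K_i$ of $\mathbb T^m$ with the following property. For each small $h$, put*
$$D(x)=\max_iD_i(hK_ix).$$
*There is a function $R_h$ such that, for each smooth $\eta$ with small $C^1$ norm, $M$ carries a flow $\Phi$ isomorphic to the suspension of $T$ under $R=R_h+\eta$. The isomorphism is $(x,s)\mapsto\Phi_s(\iota x)$ for a map $\iota:\mathbb T^m\to M$.*

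*Moreover, if $D(x)<\infty$ and $x',x''$ are within $e^{-C_1D(x)}$ of $x$, then $c\le R(x')\le C_1D(x)$ and*
$$|R(x')-R(x'')|+\sup_{0\le s\le R(x')}\operatorname{dist}(\Phi_s\iota x',\Phi_s\iota x'')\le e^{C_1D(x)}|x'-x''|.\tag{2}$$
*The constants $c,C_1>0$ do not depend on $\eta$.*

*Proof.* **Step 1: cancelling the return map.** Choose an admissible flow on $M$ that equals $\partial_s$ on a solid torus $D^m\times S^1$. Choose a section $S$ and a connected transversal $E_0\supset S$, both meeting a thinner solid torus in a single meridian disk, with centre $o$. We arrange that $E_0$ meets $\partial M$ if $\partial M\neq\emptyset$. If $M$ is non-orientable, we add a band along an orientation-reversing loop, so that $E_0$ is non-orientable.

Put $E=E_0\setminus\{o\}$. Multiply its density, in a small neighbourhood of $o$, by a function that makes it $|z|^{-2m}dz$ near $o$. Inversion shows that $E$ has a Euclidean end. The return map $P$ of $S$ is the identity near $o$. By Proposition 9, its extension by the identity belongs to $G(E)$.

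A plug realizing $P^{-1}$ uses only a compact part of $E$. Extend the modified density from that part smoothly over $o$. Every function on the meridian disk extends to a first integral on the solid torus. So this density is the flux of another smooth invariant density on $M$. With that density, $P^{-1}\in G(E_0)$.

**Step 2: passing to one box.** In the interior of a cube of $S$, choose a very small box $Q$. Identify it almost everywhere with $\mathbb T^m$, scaling Haar measure. Divide $S\setminus Q$ into pairs of disjoint congruent cubes of volume less than $|Q|$. For each pair take a 3-cycle with a box inside $Q$. Their product $g_0\in G(E_0)$ has bounded periods, and almost every orbit of $g_0$ in $S$ contains exactly one point of $Q$.

**Step 3: the automorphism.** Elementary matrices generate $SL_m(\mathbb Z)$. Hence $T=k_I\cdots k_1$, where each $k_i$ is a shear $z_j\mapsto z_j+f(z_l)$ and $f:\mathbb T\to\mathbb T$ is smooth and vanishes on an interval. Cut the torus along a hyperplane $z_l=\text{const}$ inside that interval, obtaining $A_i\cong\mathbb T^{m-1}\times[0,1]$. We take $k_1=k_2=\mathrm{id}$, with disjoint cuts. Put $K_i=k_i\cdots k_1$.

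Embed $A_i$ in $S\setminus Q$, preserving measure and orientation, so that translation in $z_j$ is rotation about an axis $\mathbb R^{m-2}$. To do this, rotate a thin collar of a hypersurface $\mathbb T^{m-2}$ in a half-space of $\mathbb R^{m-1}$. The shear $k_i$, extended by the identity, is the endpoint of a compactly supported measure-preserving isotopy preserving $A_i$. During this isotopy the region enclosed by $A_i$ makes an integer number of full turns.

If $h_s$ is the isotopy of a small $h$, continue with $h_sk_ih_s^{-1}$, which is supported inside $A_i$. We obtain a smooth plug acting on $A_i$ as $hk_ih^{-1}$. Outside the flow box over $A_i$, it does not depend on $h$.

By Lemma 2, a fixed $c_i\in G(E_0)$ supported in $S$ carries $Q$ onto $A_i$ and respects torus coordinates. For $i=1,\dots,I$, stack the plug for $c_i$, the smooth plug, and the plug for $c_i^{-1}$. Follow these by the plugs for $g_0$ and $P^{-1}$, and insert the stack just downstream of $E_0$.

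Almost every orbit now meets $Q$, and the return map to $Q$ is $hTh^{-1}$. A return involves a bounded number of old return segments and plug crossings. So its duration has exponential tails.

Let $A_i^-$ and $A_i^+$ be the entrance and exit of the smooth flow box over $A_i$. Let $\iota x\in A_1^-$ be the point with coordinate $hx$. This gives a suspension of $T$ with some roof $R_h\ge 2c>0$. The interiors of $A_1$ and $A_2$ cover $\mathbb T^m$. So a partition of unity and a time change in their flow boxes add $\eta$ to the roof.

**Step 4: regularity.** Call the orbit segment from $A_i^+$ to its first hit with $\bigcup_jA_j^-$ a *leg*. Legs depend neither on $h$ nor on $\eta$. Almost every leg ends on $A_{i+1}^-$, with indices modulo $I$, and keeps its torus coordinate. Up to a constant, $R_h(x)$ is the sum of the durations of the legs with coordinates $hK_ix$.

Let $\Sigma_t^i$ be the set of coordinates whose $i$-th leg lasts longer than $t$, or comes within $e^{-t}$ of an edge $\partial A_j^\pm$. The flux through a strip of width $Ce^{-t}$ along the edges is $O(e^{-t})$, and distinct legs are disjoint. Hence $|\Sigma^i_t|\le Ce^{-ct}$.

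Suppose $y\notin\Sigma_t^i$ with $t\ge1$. By Gronwall's inequality and transversality, the ball of radius $e^{-Ct}$ about $y$ misses $\Sigma_{2t}^i$, and the duration is $e^{Ct}$-Lipschitz on it. Put
$$D_i(y)=\inf\{t\ge1:y\notin\Sigma_t^i\}.$$
For large $t$, the $e^{-t}$-neighbourhood of $\{D_i\ge t\}$ lies in $\Sigma^i_{t/C}$. So $D_i$ is a depth function. Summing over the legs, and applying Gronwall's inequality to $\Phi$, gives (2). ∎

## 6. Slow recurrence to the singularities

An orbit could return repeatedly to the places where $D$ is large. We choose $h$ to control this.

We use a Markov partition for $T$ [Bo]. It gives a stationary mixing finite-state Markov chain $(\omega_j)_{j\in\mathbb Z}$, with law $\mathbf P$ and shift $\sigma$. It also gives a map $\pi$ that carries $\mathbf P$ to Haar measure and satisfies $\pi\sigma=T\pi$. For some $\lambda<1$, sequences agreeing on $[-\ell,\ell]$ have images at distance at most $C\lambda^\ell$. For nonnegative functions $f_1,\dots,f_q$ depending on disjoint intervals of coordinates,
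$$\int f_1\cdots f_q\,d\mathbf P\le C^q\prod_i\int f_i\,d\mathbf P.\tag{3}$$

**Proposition 11.** *There are a small $h$ and $\varepsilon>0$ such that, for every $\delta>0$, there are $L_0,C$ with*
$$\int\exp\Big(\varepsilon\sum_{j=0}^{n-1}(D\,1_{D\ge L_0})(T^jx)\Big)dx\le Ce^{\delta n}\qquad(n\ge1).\tag{4}$$

*Proof.* We choose $h$ at random. By Hölder's inequality, it suffices to prove (4) almost surely for $\Delta\circ hK$, where $(\Delta,K)$ is any one of the pairs $(D_i,K_i)$. Let $U_t$ be the $e^{-t}$-neighbourhood of $\{\Delta\ge t\}$. Then $|U_t|\le Ce^{-at}$, with one $a$ for all $i$. The map $T$ has at most $e^{C_0n}$ points of period at most $n$. Fix
$$\beta=2(C_0+1)/a,\qquad\text{an integer }k>(m+1)/a,\qquad A=2k\beta+2.$$

**Step 1: the random diffeomorphism.** Let $\mathcal V$ be the space of divergence-free trigonometric polynomial fields of degree at most $k+1$. Evaluation at $k$ points $y_i$ with mutual distances at least $r$ has a right inverse of norm at most $Cr^{-2k}$. Indeed, to prescribe a value at $y_1$ and zero at the other points, take $\operatorname{div}(p\,\Theta)$. Here
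$$p(z)=\prod_{i>1}\sum_l\big(1-\cos2\pi(z-y_i)_l\big),$$
and $\Theta$ is a suitable antisymmetric matrix of degree one vanishing at $y_1$.

Choose independent $v_n$, uniformly distributed in the ball of radius $\varepsilon_0e^{-An}$ in $\mathcal V$. Let $h_n=\exp v_n\circ\dots\circ\exp v_1$ and $h=\lim h_n$. The limit exists in $C^\infty$ and is uniformly bi-Lipschitz. It is small if $\varepsilon_0$ is small.

Condition on all $v_j$ with $j\ne n$. We claim:

$(*)$ *The law of $hy$ has density at most $Ce^{Cn}$. For large $n$, so does the law of $(hy_1,\dots,hy_k)$, provided the $y_i$ are $ce^{-\beta n}$-separated.*

The derivative of $v_n\mapsto(h_ny_i)_i$ differs from an evaluation map by $O(\varepsilon_0e^{-An})$. Since $A>2k\beta$, on slices parallel to the range of the right inverse this map multiplies distances by at least $ce^{-2k\beta n}$. Fubini's theorem gives the density bound. The later factors of $h$ preserve volume and so preserve the bound. For one point the right inverse is bounded, and the argument works for every $n$.

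**Step 2: few deep visits at each scale.** By $(*)$ with $n=1$ and Borel–Cantelli, almost surely, for large $n$, no point $y$ of period at most $n$ has $hKy\in U_{\beta n/2}$. The matrices $(T^p-I)^{-1}$ are uniformly bounded. So a point that returns within $e^{-\beta n}$ of itself in at most $n$ steps is $Ce^{-\beta n}$-close to such a periodic point.

It follows that, for $b\ge\beta$, the points of an orbit segment of length $n$ that $hK$ sends into $U_{bn}$ are $e^{-\beta n}$-separated. Suppose there are $k$ of them. Replace the initial point by a point of a net of mesh $e^{-(b+C)n}$. The $k$ points remain $ce^{-\beta n}$-separated and are sent into $U_{bn-1}$. By $(*)$, the probability that this occurs for some segment is at most
$$Cn^k\,e^{m(b+C)n}\,e^{Cn}\,e^{-akbn}.$$
Since $ak>m+1$, this is summable for a large fixed $b$.

Fix a large integer $w$. We conclude that there is a deterministic $k'$ such that, almost surely, for all large $t$,
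$$\#\{0\le j<4wt:\ hKT^jx\in U_t\}\le k'\quad\text{for every }x.\tag{5}$$

**Step 3: one progression of scales.** Choose a reference point $\omega^{(t)}$ in each cylinder on $[-wt,wt]$. Let $I_t(\omega)=1$ if $h_tK\pi\omega^{(t)}$ is within $e^{-t}/2$ of $\{\Delta\ge t\}$, and let $I_t(\omega)=0$ otherwise. Then $I_t$ depends only on that cylinder and on $v_1,\dots,v_t$. For $w$ large and $\varepsilon_0$ small,
$$\Delta(hK\pi\omega)\ge t\ \Longrightarrow\ I_t(\omega)=1\ \Longrightarrow\ hK\pi\omega\in U_t.$$

Fix a large $\Lambda=2^q$. For a power of two $t_1$, put $t_i=t_1\Lambda^{i-1}$ and $n_i=4wt_i$. Define functions $H_i$ of $\omega_0,\dots,\omega_{n_i-1}$ by
$$H_i=\sum_{l=0}^{\Lambda-1}H_{i-1}\circ\sigma^{ln_{i-1}}+t_i\min\Big(k',\sum_{j=wt_i}^{3wt_i-1}I_{t_i}\circ\sigma^j\Big),$$
omitting the first sum when $i=1$. Let $\varepsilon_1=a/(4k')$, $Z_0=1$ and $Z_i=\int e^{\varepsilon_1H_i}d\mathbf P$.

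Fix $\omega$ and condition on $v_1,\dots,v_{t_{i-1}}$, with no conditioning if $i=1$. The first sum is then determined. By $(*)$, the last term is nonzero with probability at most
$$Cn_ie^{Ct_i/\Lambda-at_i}\le Ce^{-at_i/2}.$$
That term is at most $k't_i$. So (3) gives
$$\mathbb E[Z_i\mid v_1,\dots,v_{t_{i-1}}]\le CZ_{i-1}^\Lambda,$$
with $C$ independent of $i$ and $t_1$. Consequently
$$\sup_i\frac{\log Z_i}{n_i}\le\zeta(t_1):=\sum_i\frac1{n_i}\log^+\frac{Z_i}{Z_{i-1}^\Lambda},\qquad \mathbb E\,\zeta(t_1)\le\frac C{t_1}.$$
Thus $\zeta(t_1)\to0$ almost surely along powers of two. Fix an $h$ for which this and (5) hold.

**Step 4: summation.** Take $t_1$ large. Given $n$, let $J$ be the least index with $n_J\ge n$. By (5), the minimum with $k'$ in the definition of $H_i$ has no effect. Each site lies in the middle half of its block of length $n_i$ for half of the shifts of the block grid. Therefore
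$$\sum_{j<n}\sum_{i\le J}t_iI_{t_i}\circ\sigma^j\le\frac2{n_J}\sum_{p=0}^{n_J-1}\big(H_J\circ\sigma^{-p}+H_J\circ\sigma^{n_J-p}\big).$$
By Jensen's inequality and (3), the exponential moment of order $\varepsilon_1/2$ of the left side is at most
$$CZ_J^2\le C\exp\big(2\zeta(t_1)(\Lambda n+n_1)\big).$$

By (5), the corresponding sum over $i>J$ is at most $2k't_*$, where $t_*$ is the largest scale contributing to it. Also $\mathbf P(t_*=t_i)\le Cn_ie^{-at_i}$. So this part has a bounded exponential moment of order $\varepsilon_1/2$.

Finally, if $L_0$ is a power of two, then
$$(\Delta1_{\Delta\ge L_0})(hK\pi\omega)\le2\sum_{t=2^p\ge L_0}tI_t(\omega).$$
These scales form $q$ progressions of ratio $\Lambda$. Hölder's inequality gives (4), with $\varepsilon=\varepsilon_1/(8q)$, once $L_0$ is large. ∎

## 7. Exponential mixing

Fix $h$ from Proposition 11. Write $x_j=T^j\pi\omega$.

### 7.1 Regeneration

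Choose $C_2$ with $e^{C_1/C_2}\le\lambda^{-1/2}$. Take $\delta=\varepsilon/(18C_2)$ in (4), and then a large integer $L\ge C_2L_0$.

Let $\ell_j(\omega)$ be the least $\ell\ge L$ such that the cylinder of $\omega$ on $[j-\ell,j+\ell]$ contains a sequence with $D(x_j)\le\ell/C_2$. The event $\{\ell_j\le\ell\}$ depends only on that cylinder, and $\ell_j\le\max(L,\lceil C_2D(x_j)\rceil)$. If $\omega'$ agrees with $\omega$ on $[j-r,j+r]$ with $r\ge\ell_j$, then the left side of (2) for $x_j,x'_j$ is at most $C\lambda^{r/2}$.

Call $k$ a *cut* if $\ell_j\le L+|j-k|$ for all $j$. If $k$ is not a cut, some $j$ has $C_2D(x_j)>L+|j-k|$. So if $[0,n)$ contains no cut, one of two things happens:

- some $j\notin[-n,2n)$ has $C_2D(x_j)\ge\operatorname{dist}(j,[0,n))$; or
- $\sum_{-n\le j<2n}(D1_{D\ge L_0})(x_j)\ge n/(3C_2)$.

Both events have probability at most $Ce^{-cn}$, by the exponential tails of $D$ and by (4).

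Let $\nu$ be $\mathbf P$ conditioned on $0$ being a cut. Let $F$ be the shift to the next cut, and let $\tau$ be the sum of $R(x_j)$ up to that cut. Then $(F,\nu)$ is ergodic, and $\Phi$ is a factor of its suspension under $\tau\ge c$. The gap between cuts has exponential tails. By (4) and the bound $R\le C_1D$, so does $\tau$.

For successive cuts $k_n<k_{n+1}$, define the *state* $s_n=\omega_{[k_n-L,k_n+L]}$ and the *block* $w_n=\omega_{[k_n-L,k_{n+1}+L]}$. The event that $0$ is a cut is the intersection of an event depending on $\omega_{(-\infty,L]}$ and one depending on $\omega_{[-L,\infty)}$. On this event, the past blocks depend only on the first half and the future blocks only on the second. Hence, given $s_0$, past and future blocks are independent.

Thus $(w_n)$ is a stationary Markov chain whose memory passes through the finite irreducible chain $(s_n)$. In particular (3) holds for blocks. None of this structure depends on $\eta$.

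Let $\operatorname{var}_n$ denote the largest oscillation over sequences with the same blocks $w_{-n},\dots,w_n$, for $n\ge0$. For $k_0\le j<k_1$, such sequences agree around $j$ up to radius
$$L+\min(j-k_0,k_1-j)+n\ge\ell_j.$$
Summing over $j$ gives $\operatorname{var}_n\tau\le C\lambda^{n/2}$.

Put $\theta=\lambda^{1/4}$. Sinai's lemma ([Bo, Lemma 1.6], whose proof does not use finiteness of the alphabet) gives
$$\tau=\tau^++\chi-\chi\circ F.$$
Here $\tau^+$ depends only on $(w_n)_{n\ge0}$, the function $\chi$ is bounded, and $\operatorname{var}_n\chi+\operatorname{var}_n\tau^+\le C\theta^n$. We write $\tau_n$ and $\tau_n^+$ for Birkhoff sums.

### 7.2 Transfer operators

On functions of $y=(w_n)_{n\ge0}$, use the norm $|f|_\infty+|f|_\theta$, where $|f|_\theta=\sup_n\theta^{-n}\operatorname{var}_nf$. Define
$$\mathcal L_sf(y)=\sum_w\nu(w_{-1}=w\mid s_0)\,e^{-s\tau^+(wy)}f(wy).$$
By the tail bound, $\mathcal L_s$ is analytic in a strip about the imaginary axis. For $\operatorname{Re}s>0$ its spectral radius is less than one. The weight of a word $u$ in $\mathcal L_0^n$ depends only on $s_0$ and is at most $C\nu[u]$. So, for real $\xi$,
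$$|\mathcal L_{i\xi}^nf|_\theta\le\theta^n|f|_\theta+C|\xi||f|_\infty,\qquad |\mathcal L_{i\xi}^nf|_\infty\le C\|f\|_{L^1}+C\theta^n|f|_\theta.\tag{6}$$
Also $|\mathcal L_{i\xi}f|_\infty\le|f|_\infty$. The unit ball is compact in $L^1$. By (6) and Hennion's theorem [He], $\mathcal L_{i\xi}$ has essential spectral radius less than one.

**Lemma 12.** *There is a smooth $\eta$, arbitrarily small in $C^1$, and there are $\varepsilon_2,C>0$, such that $\|(I-\mathcal L_s)^{-1}\|\le|s|^C$ whenever $|\operatorname{Re}s|\le\varepsilon_2$ and $|\operatorname{Im}s|$ is large.*

*Proof.* For each $k\ge1$, choose smooth functions $0\le b_{k,\alpha}\le1$ on $\mathbb T^m$ such that the sets $\{b_{k,\alpha}=1\}$ cover the torus. We require the supports to have diameter at most $2^{-k}$ and bounded overlap, and $\|b_{k,\alpha}\|_{C^r}\le C_r2^{kr}$. Put
$$\eta=\varepsilon_0\sum_{k,\alpha}e^{-k^{3/2}}\zeta_{k,\alpha}b_{k,\alpha},$$
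where the $\zeta_{k,\alpha}$ are independent, with a common smooth density supported in $[-1,1]$. This function is always smooth, and it is small if $\varepsilon_0$ is.

Let $2^{p-1}\le|\xi|\le2^{p+2}$, and let $n$ be the least integer with $\theta^n\le2^{-20p}$. Let $\mathcal H$ be the $\sigma$-algebra generated by the blocks $w_j$ with $j\notin[n,2n)$. Take two copies $y,y'$ of the block sequence, conditionally independent given $\mathcal H$. Then
$$J(\xi):=\big\|\nu(e^{-i\xi\tau_{3n}}\mid\mathcal H)\big\|_{L^2}^2=\int e^{-i\xi(\tau_{3n}(y)-\tau_{3n}(y'))}.$$

Let $\mathcal O,\mathcal O'\subset\mathbb T^m$ be the two orbit segments in these sums, and put $\ell=\lceil\sqrt n\rceil$. We claim that, outside an event of probability $C\theta^n$, some point of $\mathcal O$ is farther than $\lambda^\ell$ from $\mathcal O'$.

By the tail bound and (3), we may assume $\#\mathcal O'\le n^2$. Given $y'$, the law of the middle $n$ blocks of $y$ is at most $C\nu$. This holds because the nonzero $n$-step transition probabilities of a finite irreducible chain are bounded below. So the first $n$ symbols after the $n$-th cut have law at most $C\mathbf P$.

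These symbols contain at least $n/(3\ell)$ disjoint windows of radius $\ell$. For each window, the cylinders whose images come within $\lambda^\ell$ of $\mathcal O'$ have total measure at most $Cn^2\lambda^\ell$. By (3), all windows are of this kind with probability at most
$$C(Cn^2\lambda^\ell)^{n/(3\ell)}\le C\theta^n.$$
This proves the claim.

Outside the exceptional event, some $b_{k,\alpha}$ with $k=O(\sqrt n)$ equals $1$ at a point of $\mathcal O$ and vanishes on $\mathcal O'$. The coefficient of $\zeta_{k,\alpha}$ in $\tau_{3n}(y)-\tau_{3n}(y')$ is then at least $\varepsilon_0e^{-Cn^{3/4}}\ge|\xi|^{-1/2}$. The characteristic function of $\zeta_{k,\alpha}$ decays faster than any power. Averaging first in this variable gives
$$\mathbb E_\eta J(\xi)\le C2^{-10p}.$$

Apply Markov's inequality and Borel–Cantelli on grids of $\xi$ with spacing $2^{-2p}$. Since $\sqrt J$ is $Cn$-Lipschitz in $\xi$, almost surely $\sqrt{J(\xi)}\le C/|\xi|$ for all large $p$ and all $\xi$ in the stated range. Fix such an $\eta$.

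Let $\|f\|_\xi=|f|_\infty+|f|_\theta/|\xi|$, and suppose $\|f\|_\xi\le1$. The functions $f$, $\xi\chi$ and $\xi\,\chi\circ F^{3n}$ are within $C|\xi|\theta^n$ of $\mathcal H$-measurable functions. Hence
$$\|\mathcal L_{i\xi}^{3n}f\|_{L^1}\le\sqrt{J(\xi)}+C|\xi|\theta^n\le C/|\xi|.$$
Using (6) for $2n$ more steps gives $\|\mathcal L_{i\xi}^{5n}\|_\xi\le C/|\xi|$.

Now take $2^p\le|\xi|\le2^{p+1}$. On a disk of small fixed radius about $i\xi$ we have $\|\mathcal L_s\|_\xi\le C$. So $\|\mathcal L_s^j\|_\xi\le|\xi|^C$ there for $j\le5n$. On the vertical diameter, $\|\mathcal L_s^{5n}\|_\xi\le C/|\xi|$. The function $\log\|\mathcal L_s^{5n}\|_\xi$ is subharmonic. The two-constants theorem on each half-disk therefore gives $\|\mathcal L_s^{5n}\|_\xi\le1/2$ on a smaller disk of fixed radius, for large $|\xi|$. Summing the Neumann series finishes the proof. ∎

Suppose $\mathcal L_{i\xi}f=f$ with $f\neq0$ and $\xi\neq0$. Equality of $L^2$ norms in the conditional expectation forces $f\circ F=e^{-i\xi\tau^+}f$. Then $\mathcal L_{ik\xi}f^k=f^k$ for every $k\ge1$, which contradicts Lemma 12.

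By the analytic Fredholm theorem, after decreasing $\varepsilon_2$, the resolvent $(I-\mathcal L_s)^{-1}$ is meromorphic on $|\operatorname{Re}s|\le\varepsilon_2$. Its only pole there is $0$, and it grows at most polynomially.

### 7.3 Proof of Theorem A

Let $\varphi,\psi$ have mean zero and $C^1$ norm at most one. Let $\operatorname{Cor}(t)$ be their correlation under $\Phi$, for its normalized invariant density. Put
$$\varphi_s(\omega)=\int_0^{\tau(\omega)}e^{st}\varphi(\Phi_t\iota x_0)\,dt,\qquad f_s=e^{-s\chi}\varphi_s,\qquad g_s=e^{s\chi}\psi_{-s}.$$
For small $\operatorname{Re}s>0$, splitting orbits at the cuts expresses the Laplace transform as
$$\Big(\int\tau\,d\nu\Big)\widehat{\operatorname{Cor}}(s)=B(s)+\sum_{n\ge1}\int f_s\,(g_s\circ F^n)\,e^{-s\tau_n^+}d\nu.\tag{7}$$
The term $B(s)$ comes from pairs of times in the same block. By the tail bound, it is bounded and holomorphic in a strip about the imaginary axis.

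Let $W=\exp(\varepsilon_3\sup_{[w_0]}\tau)$ for a small fixed $\varepsilon_3>0$, and decrease $\varepsilon_2$ below $\varepsilon_3/2$. Split $\varphi_s$ at the returns of $T$ and use (2), as we did for $\tau$. This gives
$$|f_s|\le CW,\qquad \operatorname{var}_nf_s\le C(1+|s|)\theta^nW$$
on each cylinder $[w_0]$. The same bounds hold for $g_s$. They also hold for $f_s^+=\nu(f_s\mid w_0,w_1,\dots)$, because the conditional law of the past depends only on $s_0$. Hence $\|\mathcal L_sf_s^+\|\le C(1+|s|)^2$.

Taking martingale differences, write $g_s=\sum_{k\ge0}g_{s,k}$. Here $g_{s,k}$ depends only on the blocks of index at least $-k$, and $|g_{s,k}|\le C(1+|s|)\theta^kW$. By (3), the tail bound and Hölder's inequality, for small $\varepsilon_2$,
$$\int W\,(W\circ F^n)\,e^{\varepsilon_2\tau_n}d\nu\le C\theta^{-n/2}.\tag{8}$$

Insert the expansion of $g_s$ in (7). By (8), the terms with $n\le k$ converge absolutely on $|\operatorname{Re}s|\le\varepsilon_2$. The terms with $n>k$ add up to
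$$\sum_{k\ge0}\int\big[(I-\mathcal L_s)^{-1}\mathcal L_sf_s^+\big]\;e^{-s\tau_k^+}\,(g_{s,k}\circ F^k)\,d\nu,$$
which also converges by (8). So $\widehat{\operatorname{Cor}}$ extends meromorphically to the strip, with polynomial growth and no pole except possibly $0$. By ergodicity, $s\,\widehat{\operatorname{Cor}}(s)\to0$ as $s\downarrow0$. So there is no pole at $0$ either. All bounds are uniform in $\varphi$ and $\psi$.

Convolve $\operatorname{Cor}\cdot1_{t\ge0}$ with a smooth probability kernel of width $r$. Since $\operatorname{Cor}$ is Lipschitz, this changes it by $O(r)$ for $t\ge r$. The Laplace transform is multiplied by a rapidly decaying function of $rs$. Moving the inversion contour to $\operatorname{Re}s=-\varepsilon_2/2$ gives
$$|\operatorname{Cor}(t)|\le Cr+Cr^{-C}e^{-\varepsilon_2t/2}.$$
Taking $r=e^{-\gamma t}$ with $\gamma$ small proves exponential mixing.

Finally, Moser's theorem gives a diffeomorphism of $M$ carrying the invariant density of $\Phi$ to $\mu$. Conjugating by it completes the proof. ∎

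## 8. Proof of Corollary B

Apply Theorem A with normalized Lebesgue measure. Then $\int\rho(t)\psi=\int\rho_0\,(\psi\circ\Phi_t)$.

Extend and mollify $\rho_0\in H^\alpha$ and a mean-zero $\psi\in H^1$ at scale $r$. Theorem A gives
$$\Big|\int\rho(t)\psi\Big|\le C\big(r^\alpha+r^{-d-2}e^{-\gamma t}\big)\|\rho_0\|_{H^\alpha}\|\psi\|_{H^1}.$$
Optimizing in $r$ proves the first estimate.

For $\rho_0\in L^\infty\cap W^{\alpha,1}$, mollify $\rho_0$ and the indicator of a ball $B$, and measure the errors in $L^1$. Uniformly in $B$,
$$\Big|\int_B\rho(t)\Big|\le C(\rho_0)\big(r^\alpha+r^{-2}e^{-\gamma t}\big).$$
For a suitable $r$ the right side is at most $C(\rho_0)e^{-\gamma't}$, with $\gamma'=\alpha\gamma/(\alpha+2)$. Dividing by $|B|$ gives $\mathcal G(\rho(t))\le C(\rho_0,\kappa)e^{-\gamma't/d}$. ∎
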